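\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\def\W{\tilde{S}_n}
\def\tF{\tilde{F}}
\def\tG{\tilde{G}}
\def\tK{\tilde{K}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\G{\mathcal{G}}
\def\B{\mathcal{B}}
\def\cP{\mathcal{P}}
\def\cO{\mathcal{O}}
\def\cH{\mathcal{H}}
\def\cL{\mathcal{L}}
\def\cM{\mathcal{M}}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\pr}{pr}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{algorithm}[thm]{Algorithm}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\newtheorem{defi}[thm]{Definition}

\begin{document}
\title{A Little bijection for affine stable Grothendieck polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lam and Shimozono~\cite{LS} proved a Garsia-Little formula for affine
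Stanley symmetric functions by a bijection on reduced words. We extend the
bijection to nonreduced words and the formula to affine stable Grothendieck
polynomials, and show that it generates all their linear relations. We apply
it to prove a finiteness and sign conjecture of Lam, Schilling and
Shimozono, and the alternation of signs in the quantum $K$-theory of the
complete flag manifold.
\end{abstract}
\maketitle

\section{Introduction}

The \emph{affine stable Grothendieck polynomials} $\tG_w$, for $w$ in the
affine symmetric group $\W$, were defined by Lam~\cite{Lam}. The lowest
homogeneous part of $\tG_w$ is the affine Stanley symmetric function
$\tF_w$, which counts factorizations of reduced words. The higher parts
count factorizations of nonreduced words. Lam, Schilling and
Shimozono~\cite{LSS} showed that the $\tG_\lambda$ with $\lambda$
Grassmannian represent the Schubert classes in the $K$-theory of the affine
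Grassmannian.

Extending work of Little~\cite{Lit}, Lam and Shimozono~\cite{LS} proved
bijectively that
\begin{equation}\label{e:LS}
\sum_{w\in\Psi^+_r(v)}\tF_w=\sum_{u\in\Psi^-_r(v)}\tF_u,
\end{equation}
where $\Psi^+_r(v)$ and $\Psi^-_r(v)$ consist of the Bruhat covers
$vt_{r,b}$ with $b>r$ and $vt_{a,r}$ with $a<r$. This identity has since
been carried over to involutions~\cite{MZ,Zha}, and Pawlowski~\cite{Paw}
used it to build a signed Lascoux-Sch\"utzenberger tree for bounded affine
permutations. For finite permutations, $K$-theoretic transition formulae
were found algebraically by Lascoux~\cite{Las} and Lenart~\cite{Len}. We
know of no earlier analogue of \eqref{e:LS} for the $\tG_w$, and of no
Little bijection for nonreduced words, even in the finite case.

This article supplies both. Our main result (Theorems~\ref{t:main}
and~\ref{t:bij}) is a bijective proof of the finite identity
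\[
\sum_{w\in U^+_R(v)}(-1)^{\ell(w)}\tG_w=
\sum_{u\in U^-_R(v)}(-1)^{\ell(u)}\tG_u .
\]
Here $R$ is any set of residues modulo $n$, and $U^\pm_R(v)$ consists of the
$w\ge v$ for which all atoms of $[v,w]$ lie in $\Psi_R^\pm(v)$. For one
residue and in degree $\ell(v)+1$, we recover \eqref{e:LS} and its
bijection. The key lemma is a version, valid for infinite Coxeter groups, of
a theorem of Jahn and Stump~\cite{JS}.

It was observed experimentally in~\cite{LS} that the equations \eqref{e:LS}
suffice to expand $\tF_w$ in affine Schur functions. We prove this in
$K$-theory, and obtain a basis of all linear relations among the $\tG_w$
(Theorem~\ref{t:tree}). The expansion coefficients are thus characterized by
our identity, which lets us recognize them as Euler characteristics. We
conclude that every $\tG_w$ is a finite, sign-alternating combination of the
$\tG_\lambda$ (Theorem~\ref{t:pos}), as predicted in
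\cite[Conjecture~7.21]{LSS}. The same construction gives the signs of the
Schubert structure constants in the $K$-homology of the affine Grassmannian
of $SL_n$ and, by Kato's theorem~\cite{Kat}, in the quantum $K$-theory of
the flag manifold (Theorem~\ref{t:hom} and Corollary~\ref{c:QK}). These are
the nonequivariant type $A$ cases of conjectures in~\cite{LSS,Kum2,LM}.

Other conjectures of~\cite{LSS} were settled by Baldwin and
Kumar~\cite{BK}, who treat the product in $K$-cohomology, and by Bai and
Guo~\cite{BG}. In $K$-homology, Brahma~\cite{Bra} recently proved
equivariant sign alternation for Pieri products of ideal sheaves. Our proof
of the signs is geometric and follows the method of Brion~\cite{Bri}. It
does not give a cancellation-free combinatorial rule.

\section{Affine stable Grothendieck polynomials}

\subsection{Affine symmetric group}
Fix $n\ge2$. We regard $\W$ as the group of bijections $w$ of $\Z$ with
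$w(i+n)=w(i)+n$ and $\sum_{i=1}^n(w(i)-i)=0$, and write
$w=[w(1),\dots,w(n)]$. For $p\not\equiv q \pmod n$ the reflection $t_{p,q}$
exchanges $p+kn$ and $q+kn$ for all $k$. The $s_i=t_{i,i+1}$,
$i\in\Z/n\Z$, are Coxeter generators. Length is denoted by $\ell$, Bruhat
order by $\le$, and its covering relation by $\lessdot$. For $p<q$ one has
the standard criterion (see \cite[Section~8.3]{BB})
\begin{equation}\label{e:cover}
u\lessdot ut_{p,q}\iff
u(p)<u(q)\text{ and no $c\in(p,q)$ has }u(p)<u(c)<u(q).
\end{equation}
An \emph{atom} of $[v,w]$ is an element $u$ with $v\lessdot u\le w$.

Let $\W^-$ be the set of \emph{Grassmannian} elements, those with
$w(1)<\dots<w(n)$. Since they correspond to partitions, we denote them by
$\lambda,\mu,\nu$, and write $|\lambda|$ for the Coxeter length.

We use two forms of the lifting property, valid for a simple reflection $s$
of any Coxeter group \cite[Sections~5.9 and~5.11]{Hum}.
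\begin{itemize}
\item[(L1)] If $u\lessdot u'$, $us>u$ and $u'\ne us$, then $u's>u'$ and
$us\lessdot u's$.
\item[(L2)] The maps $u\mapsto\min(u,us)$ and $u\mapsto\max(u,us)$ preserve
order.
\end{itemize}
The rule $u*s=\max(u,us)$ extends to the associative \emph{Demazure
product}. We write $\delta(a)$ for the Demazure product of the letters of a
word $a$. Then $a$ has a subword which is a reduced word for $v$ exactly
when $v\le\delta(a)$.

\subsection{Hecke decompositions}
Let $A\subsetneq\Z/n\Z$. A \emph{cyclically decreasing word} for $A$ lists
each element of $A$ once, with $i+1$ to the left of $i$ whenever both occur.
These words differ by commutations and are the reduced words of one element
$w(A)$.

Let $\alpha=(\alpha_1,\dots,\alpha_m)$ be a sequence of nonnegative
integers. An \emph{$\alpha$-sequence} is a tuple
$\mathbf A=(A_1,\dots,A_m)$ of proper subsets of $\Z/n\Z$ with
$|A_j|=\alpha_j$. Its \emph{word} is a concatenation of cyclically
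decreasing words for $A_1,\dots,A_m$. We call $\mathbf A$ a \emph{Hecke
$\alpha$-decomposition} of $\delta(\mathbf A)=w(A_1)*\dots*w(A_m)$. For
$U\subset\W$ let $\cH_\alpha(U)$ be the finite set of $\alpha$-sequences
with $\delta(\mathbf A)\in U$.

\begin{defi}
Summing over all $\alpha$, taken up to trailing zeros, put
\[
\tK_w(x)=\sum_\alpha|\cH_\alpha(\{w\})|\,x^\alpha,\qquad
\tG_w(x)=(-1)^{\ell(w)}\tK_w(-x).
\]
\end{defi}

We mostly use the signless series $\tK_w$. It is symmetric, and its lowest
part, of degree $\ell(w)$, is $\tF_w$. The affine Schur functions
$\tF_\lambda$, $\lambda\in\W^-$, are linearly independent, and hence so are
the $\tK_\lambda$. See~\cite{Lam,LSS}.

\section{The affine Garsia-Little formula in $K$-theory}

\subsection{The formula}
Let $R\subset\Z$ satisfy $R+n=R$. For $v\in\W$ define
\begin{align*}
\Psi^+_R(v)&=\{vt_{p,q}\gtrdot v\mid p<q,\ p\in R,\ q\notin R\},\\
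\Psi^-_R(v)&=\{vt_{p,q}\gtrdot v\mid p<q,\ p\notin R,\ q\in R\},\\
U^\pm_R(v)&=\{w\ge v\mid\text{every atom of $[v,w]$ lies in }
\Psi^\pm_R(v)\}.
\end{align*}
When $R=r+n\Z$ we use the subscript $r$. Note that
$U^+_R(v)\cap U^-_R(v)=\{v\}$. The next lemma is proved in
Section~\ref{s:cox}.

\begin{lem}\label{l:U}
\begin{enumerate}
\item The sets $U^\pm_R(v)$ are finite.
\item $U^+_r(v)$ is the set of tops of chains
\[
v\lessdot vt_{r,b_1}\lessdot\dots\lessdot vt_{r,b_1}\cdots t_{r,b_k},
\qquad b_1>\dots>b_k>r,\quad k\ge0.
\]
The same holds for $U^-_r(v)$ with steps $t_{a_1,r},\dots,t_{a_k,r}$ and
$a_1<\dots<a_k<r$.
\item For $z\ge v$, the sum of $(-1)^{\ell(w)-\ell(v)}$ over all
$w\in U^\pm_R(v)$ with $w\le z$ is $0$ if $z$ lies above an element of
$\Psi^\pm_R(v)$, and is $1$ otherwise.
\end{enumerate}
\end{lem}

We can now state our main result. Its proof occupies Section~\ref{s:bij}.

\begin{thm}\label{t:main}
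For all $v\in\W$ and all $R$,
\begin{equation}\label{e:main}
\sum_{w\in U^+_R(v)}\tK_w=\sum_{u\in U^-_R(v)}\tK_u .
\end{equation}
\end{thm}

To recover \eqref{e:LS}, take $R=r+n\Z$, cancel $\tK_v$, and extract degree
$\ell(v)+1$.

\begin{example}\label{x:id}
Take $n=4$, $v=s_3s_1s_0=[-1,1,4,6]$ and $r=1$. Then
\[
\tK_{[1,-1,4,6]}=\tK_{[-3,3,4,6]}+\tK_{[-2,1,4,7]}+\tK_{[-3,2,4,7]}.
\]
The last index is $vt_{-4,1}t_{-2,1}$. It has length $5$ and does not occur
in \eqref{e:LS}. Counting words with four letters gives $3=1+2+0$, and
counting words with five letters gives $17=4+10+3$.
\end{example}

\subsection{An affine Lascoux-Sch\"utzenberger tree}
Let $w\notin\W^-$. Let $r\in[1,n-1]$ be maximal with $w(r)>w(r+1)$, and let
$s\in(r,n]$ be maximal with $w(s)<w(r)$. Put
\[
v=wt_{r,s},\qquad \st(w)=(r,\ s,\ w(r)-w(s)).
\]
Put $\st(\lambda)=(0,0,0)$ for $\lambda\in\W^-$, and compare triples
lexicographically. We have
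\begin{equation}\label{e:v}
v(r+1)<\dots<v(s-1)<v(r)<v(s)<\dots<v(n).
\end{equation}
So $w\in\Psi^+_r(v)$, and Theorem~\ref{t:main} gives
\begin{equation}\label{e:tree}
\tK_w=\sum_{u\in U^-_r(v)\setminus\{v\}}\tK_u-
\sum_{u\in U^+_r(v)\setminus\{v,w\}}\tK_u .
\end{equation}
Call the $u$ on the right the \emph{children} of $w$. The choice of $r$ and
$s$ is that of Lascoux and Sch\"utzenberger; in lowest degree, compare
\cite[Theorem~3.7]{Paw}. Here a child can be longer than its parent, so
termination needs a further argument.

\begin{lem}\label{l:st}
Every child $u$ of $w$ has $\st(u)<\st(w)$.
\end{lem}
\begin{proof}
Take a chain from $v$ to $u$ as in Lemma~\ref{l:U}(2). None of its steps is
an $s_j$ with $r<j<n$. By (L1) and \eqref{e:v}, every element of the chain
is therefore increasing on $(r,n]$. In particular $u(r)<u(s)$ implies
$\st(u)<\st(w)$.

A step $t_{a,r}$ with $a<r$ lowers the entry in position $r$ and weakly
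raises the entry in position $s$. So $u(r)<u(s)$ for all $u\in U^-_r(v)$.

Now let $u\in U^+_r(v)$. A step $t_{r,b}$ raises the entry in position $r$
and weakly lowers those in $(r,n]$. By \eqref{e:v}, no step has $r<b<s$.
Consider a step $y\lessdot yt_{r,b}$ with $b>s$, and suppose that
$y(r)<y(s)=w(r)$, as is the case for $y=v$. By \eqref{e:cover} we have
$y(b)<y(s)$, and so $b\not\equiv s$. Hence $y'=yt_{r,b}$ again satisfies
$y'(r)<y'(s)=w(r)$. This finishes the proof if all steps have $b>s$.

Otherwise $u=yt_{r,s}$, where $y$ is reached by steps with $b>s$. Since
$u\ne w$, there is at least one such step, so $y(r)>v(r)=w(s)$. Thus
$u(r)=w(r)>u(s)>w(s)$, and $u(r)=y(s)<u(j)$ for $s<j\le n$. The first two
entries of $\st(u)$ are then $r,s$, and the third is less than $w(r)-w(s)$.
\end{proof}

\begin{thm}\label{t:tree}
\begin{enumerate}
\item Iterating \eqref{e:tree} terminates and gives a finite expansion
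$\tK_w=\sum_{\lambda\in\W^-}a_w^\lambda\tK_\lambda$ with
$a_w^\lambda\in\Z$.
\item The relations \eqref{e:tree}, for $w\notin\W^-$, are a $\Z$-basis of
the finite linear relations among the $\tK_w$. Their lowest degree parts are
a $\Z$-basis of the relations among the $\tF_w$.
\end{enumerate}
\end{thm}
\begin{proof}
The lexicographic order on $\Z_{\ge0}^3$ is a well-order, and each $w$ has
finitely many children. So Lemma~\ref{l:st} gives (1). It also shows that in
the free abelian group on $\W$, the relations \eqref{e:tree} together with
the elements of $\W^-$ form a unitriangular basis. The same is true of the
lowest degree parts. Now (2) follows from the linear independence of the
$\tK_\lambda$ and of the $\tF_\lambda$.
\end{proof}

In spite of the minus sign in \eqref{e:tree}, we show the following in
Section~\ref{s:pos}.

\begin{thm}\label{t:pos}
All $a^\lambda_w$ are nonnegative. That is, the finite expansion
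$\tG_w=\sum_\lambda(-1)^{|\lambda|-\ell(w)}a^\lambda_w\tG_\lambda$
alternates in sign.
\end{thm}

The case $|\lambda|=\ell(w)$ is the affine Schur positivity of $\tF_w$,
obtained in~\cite{Lam2} from work of Peterson. We do not use that result.

\section{Affine Little bijection for Hecke decompositions}\label{s:bij}

Fix $v$, $R$ and $\alpha$. A \emph{$v$-marking} of an $\alpha$-sequence
$\mathbf A$ is a choice of subsets $B_j\subset A_j$ with
$w(B_1)\cdots w(B_m)=v$ and $\sum_j|B_j|=\ell(v)$. The letters of
$A_j\setminus B_j$ are called \emph{marked}. In~\cite{LS} one letter is
marked; we allow any number.

View $B_j$ as a periodic subset of $\Z$, and call the integers outside it
the \emph{gaps} of the $j$-th factor. Every marked letter is a gap. For a
gap $i$, let $i'$ be the largest gap less than $i$, and give $i$ the label
\begin{equation}\label{e:label}
(p,q)=\bigl(z^{-1}(i'+1),\ z^{-1}(i+1)\bigr),\qquad
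z=w(B_{j+1})\cdots w(B_m).
\end{equation}
The gap is \emph{right} if $p\in R$ and $q\notin R$, and \emph{left} if
$p\notin R$ and $q\in R$. It is \emph{inverted} if it is neither right nor
left and $p>q$. These notions depend only on $i$ modulo $n$ and on the sets
$B_1,\dots,B_m$. The first entry of the label of $i$ is the second entry of
the label of $i'$. Hence \emph{the right and left gaps of each factor
alternate around the cycle $\Z/n\Z$.}

A marking is \emph{right} if every marked letter is a right or inverted gap.
It is \emph{left} if every marked letter is a left or inverted gap. The
following lemma is proved in Section~\ref{s:cox}.

\begin{lem}\label{l:mark}
An $\alpha$-sequence $\mathbf A$ has a right $v$-marking if and only if
$\delta(\mathbf A)\in U^+_R(v)$, and a left $v$-marking if and only if
$\delta(\mathbf A)\in U^-_R(v)$. Each is unique when it exists.
\end{lem}

\begin{algorithm}\label{a:little}
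The input is $\mathbf A\in\cH_\alpha(U^+_R(v)\setminus\{v\})$.
\begin{enumerate}
\item Give $\mathbf A$ its right $v$-marking.
\item In every factor, move each marked letter lying in a right gap down to
the nearest left gap. Keep all other letters. Erase the marks and call the
result $\tau(\mathbf A)$.
\item If $\delta(\tau(\mathbf A))\ne v$, output $\tau(\mathbf A)$. Otherwise
start again with $\tau(\mathbf A)$.
\end{enumerate}
\end{algorithm}

\begin{example}
Take the data of Example~\ref{x:id} and $\alpha=(1,1,1,1,1)$. Each row below
is one pass of the algorithm, with marked letters underlined.
\[
\begin{array}{|c|c|c|}\hline
\text{after step 1}&\text{after moving}&\delta(\tau(\mathbf A))\\ \hline
310\underline{1}\,\underline{1}&310\underline{0}\,\underline{0}&v\\ \hline
31\underline{0}\,\underline{0}0&31\underline{3}\,\underline{3}0&v\\ \hline
\underline{3}1\underline{3}30&\underline{2}1\underline{2}30&
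[-3,2,4,7]\\ \hline
\end{array}
\]
A nonreduced word for $[1,-1,4,6]$ is sent to a reduced word for a longer
element.
\end{example}

\begin{thm}\label{t:bij}
Steps (1) and (2) define a bijection
$\tau:\cH_\alpha(U^+_R(v))\to\cH_\alpha(U^-_R(v))$.
Algorithm~\ref{a:little} terminates and is a bijection
\[
\cH_\alpha(U^+_R(v)\setminus\{v\})\longrightarrow
\cH_\alpha(U^-_R(v)\setminus\{v\}).
\]
\end{thm}
\begin{proof}
By Lemma~\ref{l:mark}, we may identify $\cH_\alpha(U^+_R(v))$ with the set
of right-marked $\alpha$-sequences, and $\cH_\alpha(U^-_R(v))$ with the set
of left-marked ones. Moving marked letters does not change the $B_j$, so it
does not change the type of any gap. By alternation, moving down is a
bijection from the right gaps of a factor to its left gaps. No left gap is
occupied beforehand, so each $|A_j|$ is preserved, and the new marking is
left. The inverse moves each marked letter in a left gap up to the nearest
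right gap. Thus $\tau$ is a bijection.

The domain and range of $\tau$ meet in the finite set $\cH_\alpha(\{v\})$.
The directed graph of $\tau$ is therefore a union of cycles inside this set
and of disjoint paths. Each element of
$\cH_\alpha(U^+_R(v)\setminus\{v\})$ begins one path, and each element of
$\cH_\alpha(U^-_R(v)\setminus\{v\})$ ends one. The algorithm follows these
paths.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
The coefficients of $x^\alpha$ on the two sides of \eqref{e:main} are the
cardinalities of the domain and range of $\tau$.
\end{proof}

\begin{remark}
Let $R=r+n\Z$ and $\sum\alpha_j=\ell(v)+1$. There is one marked letter $i$,
and step (2) moves it to the preceding gap $i'$. If the new word is not
reduced, it has exactly two $v$-markings~\cite{LS}, and step (1) selects the
other one. This is the generalized affine Little algorithm of~\cite{LS}.
\end{remark}

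\section{Positivity}\label{s:pos}

We shall construct Euler characteristics which have known signs and satisfy
\eqref{e:main}. Theorem~\ref{t:tree} then identifies them with the
$a^\lambda_w$.

\subsection{The thick flag scheme}
Let $\G=SL_n(\C((t^{-1})))$ and $\cP=SL_n(\C[t])$. Let $\B\subset\cP$
consist of the matrices that are upper triangular at $t=0$, and let
$\B^-\subset SL_n(\C[[t^{-1}]])$ consist of those that are lower triangular
at $t=\infty$. Kashiwara's flag scheme $X=\G/\B$ is the disjoint union of
the cells $C^w=\B^-w\B/\B$, whose closures are $X^w=\bigsqcup_{u\ge w}C^u$.
Put $C_y=\B y\B/\B\cong\C^{\ell(y)}$. We use the following known facts.

\begin{itemize}
\item[(F1)] The set $V_y=yC^e$ is an affine open neighbourhood of $C^y$. It
is the nonvanishing locus of a section $\sigma_y$ of a line bundle $\cM$
independent of $y$. There is an isomorphism $V_y\cong C^y\times C_y$ whose
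second projection $\pr_y$ is the identity on $C_y$ and satisfies
$X^w\cap V_y=\pr_y^{-1}(X^w\cap C_y)$. Here $X^w\cap C_y$ is empty unless
$w\le y$, and is a point if $w=y$. See \cite{KS} and
\cite[Chapter~7]{Kum}.

\item[(F2)] For $w\le y$, the variety $X^w\cap C_y$ has codimension
$\ell(w)$ in $C_y$. It is normal and Cohen-Macaulay, with rational
singularities. The open set $C^w\cap C_y$ is smooth. Its reduced complement
$\Delta$ is an anticanonical divisor, and $(X^w\cap C_y,\Delta)$ is log
canonical. See~\cite{KSch}; the last assertion is the limit $N\to\infty$ of
the main theorem there.

\item[(F3)] Scheme-theoretic intersections of unions of the $X^w\cap C_y$
are reduced, by the compatible Frobenius splitting of
\cite[Proposition~5.3 and its proof]{KSch}. See also
\cite[Section~3]{BK}.

\item[(F4)] For the $\mathbb P^1$-bundle $p_i:X\to X_i$ attached to $s_i$,
one has $p_i^*\mathbf Rp_{i*}\cO_{X^w}=\cO_{X^{\min(w,ws_i)}}$ \cite{KS}.

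\item[(F5)] Let $\cL_r$ be the $\G$-equivariant line bundle given by the
character of $\B$ that reads the $r$-th diagonal entry at $t=0$. On $X^v$ it
has a rational section with divisor
$\pm\bigl(\sum_{u\in\Psi^+_r(v)}X^u-\sum_{u\in\Psi^-_r(v)}X^u\bigr)$.
\end{itemize}

Fact (F5) is Chevalley's formula~\cite{Kum} for the difference
$\Lambda_r-\Lambda_{r-1}$ of fundamental weights. Indeed, on $X^v$ the
extremal section for $\Lambda_i$ vanishes along a divisor $X^{vt_{p,q}}$ to
order $\#\{j\in[p,q-1]\mid j\equiv i\}$.

The $0$-Hecke ring has a basis $\{T_w\}$. Its generators $T_i=T_{s_i}$
satisfy the braid relations and $T_i^2=-T_i$. The elements
$D_u=\sum_{w\le u}T_w$ form a second basis, with $D_uD_{u'}=D_{u*u'}$. For a
morphism $f:Y\to X$ from a smooth projective variety, and a line bundle $L$
on $Y$, put
\[
[f,L]=\sum_w\chi\bigl(Y,L\otimes\mathbf Lf^*\cO_{X^w}\bigr)\,T_w,
\qquad [f]=[f,\cO_Y].
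\]
By (F1) the sum is finite and each $\cO_{X^w}$ is a perfect complex. So
$[f,L]$ is constant when $f$ varies in a connected algebraic family.

We shall equip $Y$ with a simple normal crossing divisor
$\partial Y=\sum_jY_j$, and write $Y_J=\bigcap_{j\in J}Y_j$, with
$Y_\emptyset=Y$. Given $i$, the variety $Y'=Y\times_{X_i}X$ is a
$\mathbb P^1$-bundle over $Y$ with a section. Let $\partial Y'$ be this
section plus the preimage of $\partial Y$, and let $f':Y'\to X$ be the
projection. By (F4) and base change along the flat map $p_i$,
\begin{equation}\label{e:tower}
[f']=[f](1+T_i).
\end{equation}
Repeating this for the letters of a word gives the \emph{tower} of that word
over $f$.

The tower of a reduced word for $u$ over the base point of $X$ is the
Bott-Samelson map $\pi:Z\to X$. It maps $Z\setminus\partial Z$
isomorphically to $C_u$. Some divisor $\sum m_jZ_j$ with all $m_j>0$ is
ample, because each section is relatively ample. The stratum $Z_J$ is the
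tower of the subword omitting the positions in $J$. So \eqref{e:tower} and
inclusion-exclusion give
\begin{equation}\label{e:BS}
[\pi]=D_u,\qquad [\pi,\cO(-\partial Z)]=T_u .
\end{equation}

\subsection{Transversality}
Let $f:Y\to X$ be a morphism from a smooth variety, and let $f(z)\in C^y$.
Call $f$ \emph{transverse at $z$} if $\pr_y\circ f$ is smooth at $z$.
Equivalently, the scheme $f^{-1}(C^y)$ is smooth of codimension $\ell(y)$ at
$z$. The second form shows that transversality is invariant under $\B^-$.
With (F2), it also shows that $f$ is transverse at every point where some
$\pr_{y'}\circ f$ is defined and smooth.

\begin{lem}\label{l:move}
Let $Y$ be smooth and projective. There is $\gamma\in\G$ such that
$\gamma f$ restricts to an everywhere transverse map on each $Y_J$, and
$[\gamma f,L]=[f,L]$ for all $L$.
\end{lem}
\begin{proof}
This is Kleiman's argument. Let $f(z)=by\B$ with $b\in\B^-$, and let
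$N_y\subset\B$ be the unipotent group acting simply transitively on $C_y$.
The map $\gamma\mapsto\gamma f(z)$ on $bN_yb^{-1}$ is the translate by $b$
of the inclusion $C_y\subset X$, so it is transverse at $1$.

Let $\Gamma$ be a finite product of such groups. It is an affine space, and
it maps to $\G$ by multiplication. Put $F(\gamma,z)=\gamma f(z)$. The set
$O$ of pairs $(\gamma,z)$ such that $F(\cdot,z)$ is transverse at $\gamma$
is open. The set of $z$ with $(1,z)\in O$ can only grow when factors are
added to $\Gamma$. By quasi-compactness we can arrange
$\{1\}\times Y\subset O$. As $Y$ is proper, $\Gamma^\circ\times Y\subset O$
for some nonempty open $\Gamma^\circ\subset\Gamma$.

Each $F^{-1}(C^y)\cap(\Gamma^\circ\times Y_J)$ is then smooth of codimension
$\ell(y)$ in $\Gamma^\circ\times Y_J$, and only finitely many are nonempty.
By generic smoothness of their projections to $\Gamma^\circ$, a general
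$\gamma$ has the first property. The second holds because $\Gamma$ is
connected.
\end{proof}

Suppose that $f$ is transverse. Then $Y^w=f^{-1}(X^w)$ is locally smooth
over the varieties in (F2). It inherits the local properties listed there,
and $\mathbf Lf^*\cO_{X^w}=\cO_{Y^w}$. For an upper set $I\subset\W$, let
$Y^I$ be the reduced union of the $Y^w$ with $w\in I$. By (F3),
$Y^I\cap Y^{I'}=Y^{I\cap I'}$ as schemes. Put
\[
e_u=\chi(Y^u,L)-\chi(Y^{\{w\mid w>u\}},L).
\]
Removing minimal elements from $I$ one at a time, the Mayer-Vietoris sequence
gives
\begin{equation}\label{e:add}
\chi(Y^I,L)=\sum_{u\in I}e_u,\qquad\text{and so}\qquad
[f,L]=\sum_ue_uD_u .
\end{equation}

\begin{lem}\label{l:rel}
Suppose that $f^*\cL_r$ is trivial, and write $[f,L]=\sum_wb_wT_w$. Then for
all $v$,
\[
\sum_{w\in U^+_r(v)}(-1)^{\ell(w)}b_w=
\sum_{w\in U^-_r(v)}(-1)^{\ell(w)}b_w .
\]
\end{lem}
\begin{proof}
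Since $\cL_r$ is equivariant, Lemma~\ref{l:move} lets us assume that $f$ is
transverse. Let $I^\pm$ be the upper set generated by $\Psi^\pm_r(v)$. Then
$\Delta^\pm=Y^{I^\pm}$ is a reduced Weil divisor on the normal variety
$Y^v$. By \eqref{e:add} and Lemma~\ref{l:U}(3),
\[
\sum_{w\in U^\pm_r(v)}(-1)^{\ell(w)-\ell(v)}b_w
=\sum_{z\ge v,\ z\notin I^\pm}e_z
=\chi\bigl(Y^v,L\otimes\cO(-\Delta^\pm)\bigr).
\]
By (F5) and transversality, $\pm(\Delta^+-\Delta^-)$ is the divisor of a
rational section of the trivial bundle $f^*\cL_r$. Hence
$\cO(-\Delta^+)\cong\cO(-\Delta^-)$.
\end{proof}

All our signs come from the next lemma.

\begin{lem}\label{l:KV}
Let $Q$ be a normal Cohen-Macaulay projective variety of pure dimension $d$.
Let $\Delta$ be a reduced divisor such that $Q\setminus\Delta$ is smooth,
$K_Q+\Delta$ is Cartier, and $(Q,\Delta)$ is log canonical. Suppose that
$\Delta$ is the support of an effective Cartier divisor $H$ that is nef and
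big on each component. Then $(-1)^d\chi(Q,\cO(-\Delta))\ge0$.
\end{lem}
\begin{proof}
Take a log resolution that is an isomorphism over $Q\setminus\Delta$. Every
divisor on it lying over $\Delta$ has positive multiplicity in the pullback
of $H$. So $(Q,\Delta-\epsilon H)$ is Kawamata log terminal for small
rational $\epsilon>0$. The Kawamata-Viehweg theorem
\cite[Theorem~7.26]{Deb} says that, for such a pair $(Q,\Theta)$, a Cartier
divisor $N$ with $N-K_Q-\Theta$ nef and big has no higher cohomology. It
applies to $N=K_Q+\Delta$. By Serre duality,
$(-1)^d\chi(\cO(-\Delta))=\dim H^0(Q,\cO(K_Q+\Delta))$.
\end{proof}

\subsection{Moving the pole}
Fix $\lambda\in\W^-$ and a Bott-Samelson map $\pi:Z\to X$ for $\lambda$.
Zariski locally on $Z$ we can write $\pi=h(t)\B$, where $h$ is an algebraic
family of elements of $SL_n(\C[t,t^{-1}])$. Expanding $(t+1)^{-1}$ in
$\C((t^{-1}))$, define
\[
\hat\pi=h(t+1)\,h(1)^{-1}\B .
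\]
This is an algebraic substitute for the map $\Omega SU(n)\to LSU(n)/T$ of
loop spaces used in~\cite{Lam2,LSS}. The idea of placing poles at different
points comes from Beilinson-Drinfeld fusion (see~\cite{MV}). A degeneration
from the same theory is used for another Grothendieck positivity problem
in~\cite{GKLX}.

\begin{lem}\label{l:shift}
The formula defines a morphism $\hat\pi:Z\to X$. Each $\hat\pi^*\cL_r$ is
trivial, and
$\mathbf L\hat\pi^*\cO_{X^\mu}\cong\mathbf L\pi^*\cO_{X^\mu}$ for all
$\mu\in\W^-$.
\end{lem}
\begin{proof}
Replacing $h$ by $hb$, for a family $b$ in $\B$, multiplies
$h(t+1)h(1)^{-1}$ on the right by $h(1)b(t+1)b(1)^{-1}h(1)^{-1}$. This
matrix is polynomial in $t$ and equals $1$ at $t=0$. So the local
definitions glue, and the transition functions of $\hat\pi^*\cL_r$ are $1$.

The substitution $t\mapsto t+1$ preserves $\cP$ and $\B^-$. It multiplies
$\operatorname{diag}(t^{k_1},\dots,t^{k_n})$ by an element of $\B^-$. Hence
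it induces an automorphism of $\G/\cP$ preserving every $\B^-$-orbit. The
maps $Z\to\G/\cP$ induced by $\pi$ and $\hat\pi$ differ by this
automorphism. Finally, for Grassmannian $\mu$, the scheme $X^\mu$ is the
preimage of an orbit closure under the flat map $X\to\G/\cP$.
\end{proof}

The \emph{$K$-$k$-Schur functions} $g_\lambda$ of~\cite{LSS} form the basis
of $\Z[h_1,\dots,h_{n-1}]$ dual to the $\tG_\lambda$ under the Hall pairing.
Put $\bar g_\lambda=\sum g_\mu$, summed over $\mu\le\lambda$ in $\W^-$.
Following~\cite{LSS}, let
\[
\kappa(g)=\sum_{w\in\W}\langle g,\tG_w\rangle\,T_w .
\]
By the definition of $\tG_w$, this map sends
$h_{\alpha_1}\cdots h_{\alpha_m}$ to
$\prod_j\sum_{|A|=\alpha_j}T_{w(A)}$. So $\kappa$ is a ring homomorphism.

\begin{prop}\label{p:id}
We have $[\hat\pi,\cO(-\partial Z)]=\kappa(g_\lambda)$ and
$[\hat\pi]=\kappa(\bar g_\lambda)$.
\end{prop}
\begin{proof}
The coefficients of all four elements satisfy the equations of
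Lemma~\ref{l:rel}. For the left sides this follows from
Lemma~\ref{l:shift}, and for the right sides from Theorem~\ref{t:main}. By
Theorem~\ref{t:tree}, a solution of these equations is determined by its
values on $\W^-$. There the two sides agree, by Lemma~\ref{l:shift} and
\eqref{e:BS}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:pos}]
Let $f=\gamma\hat\pi$ be given by Lemma~\ref{l:move}. The variety
$Z^w=f^{-1}(X^w)$ is empty or has pure dimension $d=|\lambda|-\ell(w)$. By
Proposition~\ref{p:id},
\[
a^\lambda_w=(-1)^d\chi\bigl(Z^w,\cO(-\partial Z)\bigr).
\]
Let $\psi:Q\to Z^w$ be the resolution of \cite[Theorem~3.36]{Kol}, which is
projective and commutes with smooth morphisms. Let $z\in Z^w$, with
$f(z)\in C^y$, and put $J=\{j\mid z\in Z_j\}$. Since $f$ is transverse on
$Z_J$, the map $\pr_y\circ f$ and local equations of the $Z_j$, $j\in J$,
define a map to $C_y\times\C^J$ that is smooth near $z$. Over a
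neighbourhood of $z$, the variety $Q$ is therefore smooth over
$Q'\times\C^J$, where $Q'$ is the resolution of $X^w\cap C_y$.

It follows that $\Delta=\psi^*\partial Z$ is a reduced simple normal
crossing divisor. It is the support of the nef and big divisor
$\psi^*\sum m_jZ_j$. As $Z^w$ has rational singularities,
$a^\lambda_w=(-1)^d\chi(Q,\cO(-\Delta))$. This is nonnegative by
Lemma~\ref{l:KV}.
\end{proof}

\subsection{Structure constants}
The ring $\Z[h_1,\dots,h_{n-1}]$ is the $K$-homology of the affine
Grassmannian of $SL_n$. The $\bar g_\lambda$ represent the structure sheaves
of Schubert varieties, and the $g_\lambda$ represent the ideal sheaves of
their boundaries~\cite{LSS,LLMS}.

\begin{thm}\label{t:hom}
Write $g_\lambda g_\mu=\sum_\nu c^\nu_{\lambda\mu}g_\nu$ and
$\bar g_\lambda\bar g_\mu=\sum_\nu\bar c^{\,\nu}_{\lambda\mu}\bar g_\nu$.
Then $c^\nu_{\lambda\mu}$ and $\bar c^{\,\nu}_{\lambda\mu}$ lie in
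$(-1)^{|\lambda|+|\mu|-|\nu|}\Z_{\ge0}$.
\end{thm}
\begin{proof}
If $u$ is not Grassmannian, neither is $w*u$. So the coefficient of $T_\nu$
in $\kappa(g_\lambda)\kappa(g_\mu)$ is
\[
c^\nu_{\lambda\mu}=(-1)^{|\lambda|+|\mu|-|\nu|}
\sum_{w*\mu=\nu}a^\lambda_w,
\]
and Theorem~\ref{t:pos} gives the first claim.

Let $w_0$ be the longest element of $S_n$. We have $T_wD_{w_0}=0$ for
$w\notin\W^-$, and hence
$\kappa(\bar g_\mu)D_{w_0}=D_\mu D_{w_0}=D_{\mu w_0}$. Let $f:Y\to X$ be the
tower of a reduced word for $\mu w_0$ over $\hat\pi$. By \eqref{e:tower} and
Proposition~\ref{p:id},
\begin{equation}\label{e:fusion}
[f]=\kappa(\bar g_\lambda)D_{\mu w_0}
=\kappa(\bar g_\lambda\bar g_\mu)D_{w_0}
=\sum_\nu\bar c^{\,\nu}_{\lambda\mu}D_{\nu w_0}.
\end{equation}

We claim that $f$ is injective on $Y\setminus\partial Y$. A point over
$z\in Z$ has image $h(t+1)h(1)^{-1}h'(t)\B$, where $\pi(z)=h\B$ and
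$h'\in SL_n(\C[t,t^{-1}])$. The matrix $h(1)^{-1}h'(t)$ is invertible at
$t=-1$. So the image determines the span of the columns of $h(t+1)$ over the
local ring at $t=-1$, and thus determines $h\cP$. Since $\lambda$ is
Grassmannian, $C_\lambda$ injects into $\G/\cP$, and we recover
$z\notin\partial Z$. On the fibre over $z$, the map $f$ is a translate of a
Bott-Samelson map, which is injective off the boundary. This proves the
claim.

Translate $f$ as in Lemma~\ref{l:move}. Put $u=\nu w_0$, $Q=Y^u$ and
$\Delta=Y^{\{w\mid w>u\}}$. If $Q$ is nonempty, it has pure dimension
$|\lambda|+|\mu|-|\nu|$. By \eqref{e:add} and \eqref{e:fusion},
$\bar c^{\,\nu}_{\lambda\mu}=\chi(Q,\cO(-\Delta))$. The local hypotheses of
Lemma~\ref{l:KV} hold by (F2).

The section $\sigma_u$ cuts out a Cartier divisor $H$ on $Q$ with support
$\Delta$. The $\sigma_y$ generate $\cM$, so $H$ is base point free. A
complete curve of $H$-degree zero maps into some $V_y$, which is affine, so
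$f$ contracts it. By the claim, such a curve lies in $\partial Y$. By
transversality on the $Y_j$, no component of $Q$ lies in $\partial Y$. Thus
$H$ is nef and big on each component, and Lemma~\ref{l:KV} applies.
\end{proof}

\begin{cor}\label{c:QK}
For $u,v,w\in S_n$, let $N^{w,d}_{u,v}$ be the coefficient of $q^d\cO^w$ in
the product of the Schubert classes $\cO^u$ and $\cO^v$ in the quantum
$K$-theory of the manifold of complete flags in $\C^n$. Then
$(-1)^{\ell(u)+\ell(v)-\ell(w)}N^{w,d}_{u,v}\ge0$.
\end{cor}
\begin{proof}
Kato's theorem~\cite{Kat}, conjectured in~\cite{LLMS}, gives
$N^{w,d}_{u,v}=\bar c^{\,\nu}_{\lambda\mu}$, where $\lambda,\mu,\nu$ are
obtained from $u,v,w$ by multiplying by suitable translations in the coroot
lattice. Such translations have even length.
\end{proof}

\section{A result on Coxeter groups}\label{s:cox}

It remains to prove Lemmas~\ref{l:U} and~\ref{l:mark}. Nothing in this
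section depends on the theorems above.

Let $(W,S)$ be a Coxeter system with $S$ finite, acting in its geometric
representation. Write $\beta_s$ for the simple root of $s$, and $t_\beta$
for the reflection in a root $\beta$. Label a cover $u\lessdot ut_\beta$ by
the positive root $\beta$. A \emph{reflection order} is a total order on the
positive roots in which any root that is a positive combination of two
others lies between them.

\begin{prop}[{Dyer \cite[Section~4]{Dy}}]\label{p:dyer}
Fix a reflection order. Every interval $[v,w]$ has exactly one maximal chain
whose labels increase from bottom to top, and this chain is
lexicographically first.
\end{prop}

In particular the increasing chain begins with the atom of least label. So
for a final segment $E$ of the order,
\begin{equation}\label{e:seg}
\text{all atoms have labels in $E$}\iff
\text{the increasing chain has all labels in $E$}.
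\end{equation}
The reverse of a reflection order is a reflection order. Hence there is also
a unique decreasing chain, and it begins with the atom of greatest label.

We use a standard construction. Let $\theta$ and $\eta$ be linear
functionals, with $\eta$ positive on the simple roots. Order the positive
roots by $\theta(\beta)/\eta(\beta)$, breaking ties lexicographically by the
coordinates of $\beta/\eta(\beta)$. This is a reflection order, because
rescaling by $\eta$ turns positive combinations into convex ones.

Suppose now that $\theta$ vanishes on no root. Call a reflection order
\emph{$\theta$-adapted} if the positive roots with $\theta>0$ form a final
segment. The orders just constructed are adapted. If $\eta(\beta_s)$ is
small enough compared with the values of $\eta$ on the other simple roots,
then $\beta_s$ is last when $\theta(\beta_s)>0$ and first when
$\theta(\beta_s)<0$. Put
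\[
U_\theta(v)=\{w\ge v\mid\theta>0\text{ on the label of every atom of }
[v,w]\}.
\]
If $v\le w'\le w$ and $w\in U_\theta(v)$, then clearly $w'\in U_\theta(v)$.
We write $\theta s$ for $\theta\circ s$.

\begin{lem}\label{l:step}
Let $w\in U_\theta(v)$ and $ws>w$.
\begin{enumerate}
\item If $\theta(\beta_s)>0$, then $ws\in U_\theta(v)$.
\item If $vs>v$, then $ws\in U_{\theta s}(vs)$.
\end{enumerate}
\end{lem}
\begin{proof}
Take an adapted order with $\beta_s$ first or last, as above. By
\eqref{e:seg}, $\theta$ is positive on all labels of the increasing chain of
$[v,w]$. No label is $\beta_s$, for it would have to be the last one,
whereas $ws>w$. For (1), append the cover $w\lessdot ws$ and use
\eqref{e:seg}.

For (2), multiply the chain on the right by $s$. By (L1) we obtain a maximal
chain of $[vs,ws]$, in which each label $\beta$ has become $s\beta$. Define
a new order by transporting the old one along $s$ on the positive roots
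other than $\beta_s$, and putting $\beta_s$ at the opposite end. This is a
reflection order. Only relations $\gamma=a\beta_s+b\beta$ with $a,b>0$ need
checking. For these $b\,s\beta=s\gamma+a\beta_s$, so $s\beta$ lies between
$s\gamma$ and $\beta_s$ in the old order, and $\gamma$ lies between $\beta$
and $\beta_s$ in the new one. The new order is $\theta s$-adapted, the new
chain is increasing, and $\theta s$ is positive on its labels. Apply
\eqref{e:seg}.
\end{proof}

A \emph{$v$-marking} of a word in $S$ is a set of marked positions such that
the unmarked letters form a reduced word for $v$. The \emph{root} of a
marked letter $s$ is $y^{-1}\beta_s$, where $y$ is the product of the
unmarked letters to its right. The marking is \emph{$\theta$-positive} if
$\theta$ is positive on all these roots. For finite $W$, the next statement
and the recursive construction in its proof are essentially those of Jahn
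and Stump \cite[Section~3]{JS}.

\begin{prop}\label{p:mark}
A word $a$ has a $\theta$-positive $v$-marking if and only if
$\delta(a)\in U_\theta(v)$. Such a marking is unique.
\end{prop}
\begin{proof}
We use induction on the length of $a$, for all $v$ and $\theta$ at once. The
empty word is clear. Write $a=a's$, $w'=\delta(a')$ and $w=w'*s$. A
$\theta$-positive $v$-marking of $a$ is of one of two kinds.
\begin{itemize}
\item[(M)] The last letter is marked, $\theta(\beta_s)>0$, and $a'$ carries
a $\theta$-positive $v$-marking.
\item[(N)] The last letter is not marked, $vs<v$, and $a'$ carries a
$\theta s$-positive $vs$-marking.
\end{itemize}

\emph{Necessity.} In case (M) we have $w'\in U_\theta(v)$. Either $w=w'$ or
Lemma~\ref{l:step}(1) applies, so $w\in U_\theta(v)$. In case (N) we have
$w'\in U_{\theta s}(vs)$. By (L2), $vs\le ws\le w'$, so
$ws\in U_{\theta s}(vs)$. Lemma~\ref{l:step}(2) gives $w\in U_\theta(v)$.

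\emph{Uniqueness.} By induction there is at most one marking of each kind.
Suppose both occur. By (M) we have $v\le w'$, so $v$ is an atom of
$[vs,w']$ with label $\beta_s$. By (N) we have $w'\in U_{\theta s}(vs)$, so
$\theta(s\beta_s)>0$. This contradicts $\theta(\beta_s)>0$.

\emph{Existence.} Let $w\in U_\theta(v)$. If $v\le w'$ and
$\theta(\beta_s)>0$, then $w'\in U_\theta(v)$, and there is a marking of
kind (M). Assume that one of these two conditions fails. If $vs>v$, then
(L2) gives $v\le w'$ and $vs\le w$, so both conditions would hold. Hence
$vs<v$, and $vs\le w'$ by (L2).

Let $u$ be an atom of $[vs,w']$, with label $\gamma$. If $u=v$, then
$v\le w'$, so $\theta(s\gamma)=-\theta(\beta_s)>0$. Otherwise (L1) and (L2)
show that $us$ is an atom of $[v,w]$ with label $s\gamma$, and again
$\theta(s\gamma)>0$. Thus $w'\in U_{\theta s}(vs)$, and there is a marking
of kind (N).
\end{proof}

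We return to $\W$. Its positive roots are
$\beta_{p,q}=\beta_{s_p}+\dots+\beta_{s_{q-1}}$, for $p<q$ and
$p\not\equiv q$. Put $\beta_{q,p}=-\beta_{p,q}$. The reflection in
$\beta_{p,q}$ is $t_{p,q}$, and $w\beta_{p,q}=\beta_{w(p),w(q)}$. With
$\mathbf 1_R$ the indicator function of $R$, define a linear functional by
\[
\theta_\epsilon(\beta_{p,q})=\mathbf 1_R(p)-\mathbf 1_R(q)+\epsilon(p-q).
\]
Replacing $R$ by its complement exchanges $+$ with $-$ and right with left,
so we treat only $U^+_R(v)$ and right markings. Note that $v$ has finitely
many covers, since each arises by inserting a letter into a reduced word for
$v$.

\begin{proof}[Proof of Lemma~\ref{l:U}]
Use the reflection order built from $\theta_0$ and
$\eta(\beta_{p,q})=q-p$. The positive roots $\beta_{p,q}$ with $p\in R$ and
$q\notin R$ form a final segment $E$, along which $q-p$ weakly decreases. By
\eqref{e:seg}, $U^+_R(v)$ is the set of tops of increasing chains from $v$
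with labels in $E$. This gives (2). It also gives (1), as there are finitely
many choices for the first label and finitely many roots after each of them.

The sum in (3) is a signed count of pairs, consisting of an increasing chain
from $v$ to some $w$ with labels in $E$, and the decreasing chain from $w$
to $z$. Consecutive labels in a chain are distinct. So, if $z\ne v$, the
concatenation has a unique edge of greatest label, and this edge is adjacent
to $w$. If its label is in $E$, transfer it to the other chain. This is a
sign-reversing involution. A pair is left over only if $w=v$ and the
decreasing chain of $[v,z]$ has no label in $E$. That happens exactly when
no atom of $[v,z]$ lies in $\Psi^+_R(v)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:mark}]
The $v$-markings of $\mathbf A$ are the $v$-markings of its word. Let $i$ be
marked in the $j$-th factor, and let $y_0$ be the product of the unmarked
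letters to its right within that factor. These letters include
$i-1,i-2,\dots,i'+1$, in this order, and include none of $i+1$, $i$, $i'$.
So $y_0^{-1}(i)=i'+1$ and $y_0^{-1}(i+1)=i+1$. The root of the marked letter
is therefore $\beta_{p,q}$, where $(p,q)$ is its label \eqref{e:label}.

Only finitely many roots $\beta_{p,q}$ arise in this way or label a cover of
$v$. Choose an irrational $\epsilon>0$ with $\epsilon|p-q|<1$ for all of
them. Then $\theta_\epsilon$ vanishes on no root, the
$\theta_\epsilon$-positive markings are the right markings, and
$U_{\theta_\epsilon}(v)=U^+_R(v)$. Proposition~\ref{p:mark} completes the
proof.
\end{proof}

\end{document}
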